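\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Hig}{\mathrm{Hig}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Cn}{C^{-1}_{\mathrm{nil}}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
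\newcommand{\cR}{\mathcal R}
\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\title{The inverse Cartier transform for mixed Hodge modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, modulo almost every prime, the Gauss--Manin system of an arbitrary morphism, the intersection complex of an arbitrary subvariety and every local cohomology module of the structure sheaf are the inverse Cartier transforms of their Hodge graded sheaves. For this purpose we extend the transform of Ogus and Vologodsky along singular characteristic varieties, and show that it commutes with all proper direct images. As consequences we obtain an untruncated de Rham--Higgs comparison for these Hodge modules, with any exponential twist, and an extension of Katz's $p$-curvature formula to singular and irregular Gauss--Manin systems.
\end{abstract}

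\section{Introduction}

Let $X$ be a smooth quasi-projective complex variety of dimension $d$. Let $X_s$ be a reduction of $X$ to characteristic $p$, equipped with a $W_2$-lifting, and let $F:X_s\to X'_s$ be the relative Frobenius. For $p>d$, Deligne and Illusie \cite{DI} decomposed $F_*\Omega^*_{X_s}$. Ogus and Vologodsky \cite{OV} introduced coefficients: their inverse Cartier transform $C^{-1}$ turns a nilpotent Higgs sheaf into a connection with the same cohomology. Schepler \cite{Sc} added logarithmic poles. By Faltings \cite{Fa}, the Gauss--Manin connection $M$ of a smooth or semistable projective family satisfies
\begin{equation}\label{main}
M_s\cong C^{-1}(\Gr M)\qquad\text{for almost all }s,
\end{equation}
where $\Gr$ refers to the Hodge filtration. This refines Katz's formula for the $p$-curvature \cite{K2}.

Sheng and Zhang \cite{SZ} began to bring mixed Hodge modules into this theory by treating intersection complexes along a normal crossing divisor. Zhang \cite{Z} added weight and Kontsevich subcomplexes. He asked for a comparison between $\nabla+df\wedge$ and $\theta-df'\wedge$ on complexes modelled on Hodge modules, and for conditions under which no truncation is needed \cite[Question 1.1]{Z}.

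These works replace a Hodge module by a subcomplex of a logarithmic complex. For a Hodge module $M$ itself, $\Gr M$ is a sheaf on $T^*X$ supported on the characteristic variety. As soon as $M$ has singularities, this variety leaves the zero section. The Higgs field is then not nilpotent, and the right side of \eqref{main} is undefined. This leads to the question that we study.

\begin{question}\label{question}
Is there an inverse Cartier transform for which \eqref{main} holds for geometric Hodge modules with arbitrary singularities, as an isomorphism of $\cD$-modules?
\end{question}

\subsection{Answers}

Let $\lambda$ be the tautological $1$-form on $T^*X$. Put $J^1X=T^*X\times\A^1$, with points $(\xi,t)$ and contact form $\alpha=\lambda-dt$. A \emph{Legendrian Higgs sheaf} is a coherent sheaf $N$ on $J^1X$ such that $\alpha$ restricts to zero on the smooth locus of its reduced support. The support may be singular and of any dimension. Multiplication by $\lambda$ is a Higgs field $\theta$ on $N$. The basic example is $\Gr M$, with $t$ acting by zero. For $f\in\cO(X)$, let $N_f$ be the direct image of $N$ under $(\xi,t)\mapsto(\xi-df,t-f)$. It is again Legendrian, with Higgs field $\theta-df\wedge$.

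\begin{theorem}\label{thmA}
There is an exact functor attaching to a Legendrian Higgs sheaf $N$, for almost all $s$, a coherent $\cD_{X_s}$-module $C^{-1}(N)$, with the following properties.
\begin{enumerate}
\item[(1)] If $\theta$ is nilpotent and $t$ acts by zero, $C^{-1}(N)$ is the Ogus--Vologodsky transform of $N'_s$. In general, $C^{-1}(N_f)\cong C^{-1}(N)\otimes(\cO,d+df)$.
\item[(2)] Regard $C^{-1}(N)$ as a sheaf on $T^*X'_s$ through its $p$-curvature. It is Zariski locally isomorphic to $p^d$ copies of the direct image of $N'_s$ under $(\xi,t)\mapsto-\xi$.
\item[(3)] $F_*\Omega^*(C^{-1}(N))\cong\Omega^*(N'_s)$ in $D(X'_s)$.
\item[(4)] $C^{-1}$ commutes with the higher direct images along every proper morphism of smooth varieties.
\end{enumerate}
\end{theorem}

The direct images in (4) are defined in \S4. Our main result is the following answer to Question \ref{question}.

\begin{theorem}\label{thmB}
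The isomorphism \eqref{main} holds for the following mixed Hodge modules on $X$:
\begin{enumerate}
\item[(1)] $\cH^i(f_*\Q^H_U)$, for any morphism $f:U\to X$ with $U$ smooth;
\item[(2)] $\cH^i(f_!\Q^H_U)$, for any morphism $f:U\to X$ with $U$ possibly singular;
\item[(3)] all subquotients $W_b/W_a$ of the weight filtrations of these modules.
\end{enumerate}
In particular it holds for the intersection complex of every irreducible closed subvariety of $X$, and for all local cohomology modules $\cH^i_Z(\cO_X)$. Moreover, property \eqref{main} passes from any mixed Hodge module to its higher direct images along projective morphisms.
\end{theorem}

A simple $\cD_X$-module is \emph{of geometric origin} if it is a summand of the intermediate extension $\mathrm{IC}(R^ig_*\Q)$, for some smooth projective family $g$ over a smooth locally closed subvariety of $X$. For such summands one must allow Frobenius to permute them, as one sees already for characters of finite order.

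\begin{theorem}\label{thmC}
Write $\mathrm{IC}(R^ig_*\Q)=S_1\oplus\dots\oplus S_m$ as filtered $\cD_X$-modules, with each $S_j$ simple. For almost all $s$ there is a permutation $\tau$ of $\{1,\dots,m\}$ such that
\[
C^{-1}(\Gr S_j)\cong(S_{\tau(j)})_s\qquad\text{for all }j.
\]
\end{theorem}

Such a decomposition exists by \cite[1.13]{De}, so the theorem covers every simple $\cD$-module of geometric origin. It extends to Hodge modules the periodicity that Krishnamoorthy and Sheng \cite{KS} found for connections on curves.

\subsection{Further consequences}

Parts (1) and (3) of Theorem \ref{thmA} immediately give the untruncated comparison sought in \cite{Z}, for the Hodge modules themselves and almost all primes.

\begin{corollary}\label{corD}
Let $M$ satisfy \eqref{main}, and let $f\in\cO(X)$ be any function. For almost all $s$,
\[
F_*(M_s\otimes\Omega^\bullet_{X_s},\nabla+df\wedge)\cong((\Gr M)'_s\otimes\Omega^\bullet_{X'_s},\theta-df'\wedge)\quad\text{in }D(X'_s).
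\]
\end{corollary}

Nothing is assumed about the properness of $f$ or about its critical points. For $M=\cO_X$, comparisons of this kind go back to \cite{OV,ACH}. The next two statements extend Katz's formula, first to singular and then to irregular systems.

\begin{corollary}\label{corE}
Let $M$ satisfy \eqref{main}. For almost all $s$, the $p$-curvature sheaf of $M_s$ is Zariski locally isomorphic to $((\Gr M)'_s)^{\oplus p^d}$ on the whole of $T^*X'_s$. If two such Hodge modules have isomorphic underlying $\cD_X$-modules, their graded sheaves are locally isomorphic on $T^*X$.
\end{corollary}

\begin{theorem}\label{thmF}
Let $U$ be smooth, $f:U\to X$ any morphism and $g\in\cO(U)$. Write $U=Y\setminus D$, with $Y$ smooth and $D$ a simple normal crossing divisor, so that $(f,g)$ extends to a projective morphism $Y\to X\times\A^1$. Let $\varrho:Y\times_XT^*X\to T^*X$ be the projection, and put
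\[
\mathcal J^i=R^{i+\dim U}\varrho_*\bigl(\Omega^\bullet_Y(\log D)\otimes\cO_{Y\times_XT^*X},\ (dg-f^*\xi)\wedge\bigr).
\]
For almost all $s$, the $p$-curvature sheaf of the reduction of $\cH^if_+(\cO_U,d+dg)$ is Zariski locally isomorphic to $((\mathcal J^i)'_s)^{\oplus p^d}$.
\end{theorem}

The closest earlier work on singular Hodge modules is Dodd's theory of gauges \cite{Do2}. It relates the Hodge filtration to a conjugate filtration of $M_s$, and thus relates $\Gr M$ to a degeneration of $M_s$. Theorem \ref{thmB} recovers $M_s$ itself. Like Dodd, we reach singular modules by pushing forward from normal crossings and using Saito's strictness.

Supports of $p$-curvature sheaves, including those of exponential Gauss--Manin systems, were studied by Kontsevich \cite{Ko}; see \cite{EV} for related computations of eigenvalues. Corollary \ref{corE} and Theorem \ref{thmF} determine the local module structure at every point. Bitoun \cite{Bi} split the Azumaya algebra $\cD$ on the regular locus of such a support, and Dodd \cite{Do1} quantized smooth exact Lagrangians. The use of splittings to compute direct images comes from \cite{BB,OV}. The expectation that Hodge graded sheaves are related to reduction modulo $p$ is, to our knowledge, due to Bezrukavnikov in the setting of flag varieties.

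Our results have two limitations. We give no explicit bound on $p$, so the truncated comparisons of \cite{Z} at small primes are not covered. Some bound is necessary even for $M=\cO_X$, by Petrov \cite{Pe}. Also, we do not prove \eqref{main} for every Hodge-theoretic subquotient of the modules in Theorem \ref{thmB}.

\subsection{Organization}

Section 2 recalls the nilpotent theory and proves two Artin--Rees statements that are uniform in $p$. In \S3 we construct $C^{-1}$. The point is that $\alpha$ becomes a nilpotent logarithmic Higgs field on a resolution of the support, and that its inverse Cartier transform descends. In \S4 we compare de Rham and Higgs direct images. Both are concentrated on a critical locus, along which the nilpotent theory applies. Section 5 treats Hodge modules, and \S6 proves the further consequences.

\section{Preliminaries}

\subsection{Convention}

Varieties are quasi-projective, and smooth varieties are taken to be connected. A \emph{log pair} $(Y,D)$ is a smooth variety with a simple normal crossing divisor, possibly empty. A morphism $g:(Y_1,D_1)\to(Y,D)$ must satisfy $g^{-1}(D)\subset D_1$. We write $\Omega^*(-)$ for logarithmic de Rham or Higgs complexes. We ignore the grading of $\Gr M$.

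Each statement involves finitely many complex varieties, sheaves and $\cD$-modules. Fix a finitely generated field $K\subset\mathbb C$ over which they are defined, and models over a smooth $\mathbb Z$-algebra $R$ with fraction field $K$. We localize $R$ freely. A \emph{point} is a homomorphism $s:R\to W_2(k)$, where $k=\overline{\mathbb F}_p$ for some $p$. A property holds for \emph{almost all} $s$ if it holds whenever $s$ inverts a fixed nonzero element of $R$. The subscript $s$ denotes reduction to $k$, and every reduction carries the lifting given by $s$.

A prime denotes the Frobenius twist, which is the reduction at the composite of $s$ with the Frobenius of $W_2(k)$. Statements about almost all reductions therefore apply to twists as well. We use the same letter for an ideal, its reduction and its twist.

By generic flatness, kernels, images, cokernels and $\Tor$ sheaves of given coherent modules commute with reduction for almost all $s$. The same holds for the cohomology of a bounded $R$-flat complex, provided that this cohomology is coherent. This applies to $\cD$-modules too, by means of good filtrations.

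\subsection{Differential operators}

In characteristic $p$, $\cD$ denotes the sheaf of crystalline differential operators. The $p$-curvature identifies the centre of $F_*\cD_{X_s}$ with $\cO_{T^*X'_s}$, over which it is an Azumaya algebra of rank $p^{2d}$ \cite[Theorem 2.2.3]{BMR}. We regard the $p$-curvature of a rank one connection as a form on the Frobenius twist. For $d+\omega$ it equals $\omega'-C\omega$, where $C$ is the Cartier operator \cite[\S7]{K2}. For $d+df$ it equals $df'$.

\subsection{The nilpotent transform}

Let $(Y,D)$ be a log pair over $k$ with a $W_2(k)$-lifting. Local logarithmic Frobenius liftings $\tilde F_i$ give $\cO_{Y'}$-linear maps
\[
\zeta_i=\frac{d\tilde F_i}{p}:\Omega^1_{Y'}(\log D')\to F_*\Omega^1_Y(\log D),\qquad
h_{ij}=\frac{\tilde F_j^*-\tilde F_i^*}{p}:\Omega^1_{Y'}(\log D')\to F_*\cO_Y.
\]
The values of $\zeta_i$ are closed, and we have $C\zeta_i=\mathrm{id}$, $\zeta_j-\zeta_i=dh_{ij}$ and $h_{ij}+h_{jk}=h_{ik}$.

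Let $(E,\theta)$ be a logarithmic Higgs sheaf on $Y'$ of level $\le\ell<p$, meaning that products of $\ell+1$ components of $\theta$ vanish. The connections $(F^*E,\nabla_{\mathrm{can}}+\zeta_i(\theta))$ glue through $\exp(h_{ij}(\theta))$ to a connection $\Cn(E)$ \cite{OV,Sc,LSZ,LSYZ}. This exact functor commutes canonically and transitively with pullback along lifted morphisms of log pairs. Indeed, the failure of such a morphism to commute with two Frobenius liftings is again measured by a map $h$, and $\exp(h(\theta))$ is the required isomorphism.

We need the comparison of \cite{OV,Sc} in a functorial form. The proof below is a variant of their argument with the torsor of Frobenius liftings.

\begin{lemma}\label{nil}
Suppose $\ell+\dim Y<p$. There are quasi-isomorphisms
\[
\Omega^*(E)\longrightarrow\mathcal A(E)\longleftarrow F_*\Omega^*(\Cn E),
\]
where $\mathcal A$ is an additive functor. They are natural in $E$, and compatible with restriction to open sets and with automorphisms of the lifted pair.
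\end{lemma}

\begin{proof}
Let $\varpi:L\to Y$ be the affine bundle of logarithmic Frobenius liftings, and put $H=\Cn E$. A local lifting $\tilde F_0$ and a basis $\omega_i$ of $\Omega^1_{Y'}(\log D')$ give fibre coordinates $u_i(\tilde F)=h_{\tilde F_0\tilde F}(\omega_i)$. Let $\mathcal A(E)\subset F_*\varpi_*\Omega^*(\varpi^*H)$ consist of the forms of total degree $<p$ in the $u_i$ and $du_i$. This subcomplex is independent of the choices. The inclusion of $F_*\Omega^*(H)$ is a quasi-isomorphism, by the polynomial Poincar\'e lemma in degrees $<p$.

Write $\theta=\sum\theta_i\omega_i$, and define the left map by
\[
e\otimes\bigwedge_{i\in I}\omega_i\longmapsto\exp\Bigl(\sum_i u_i\theta_i\Bigr)F^*e\otimes\bigwedge_{i\in I}\bigl(\zeta_0(\omega_i)+du_i\bigr).
\]
It is a map of complexes, and its values have degree at most $\ell+\dim Y$. The identities for $\zeta$ and $h$ show that it does not depend on $\tilde F_0$.

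Locally, the retraction $u=du=0$ is a quasi-isomorphism $\mathcal A(E)\to F_*\Omega^*(H)$. It remains to see that the composite $e\otimes\bigwedge\omega_i\mapsto F^*e\otimes\bigwedge\zeta_0(\omega_i)$ is one. Both sides are exact in $E$, so we may assume $\theta=0$. The assertion is then the logarithmic Cartier isomorphism tensored with $E$, since $F_*\Omega^*_Y(\log D)$ has locally free terms and cohomology.
\end{proof}

\subsection{Uniform Artin--Rees lemmas}

\begin{lemma}\label{ff}
Let $\pi:P\to W$ be a proper morphism of $K$-varieties, $J\subset\cO_W$ an ideal, $\cF$ a coherent sheaf on $P$, and $\cG\subset\pi_*\cF$ a coherent subsheaf. There is $c$ such that, for almost all $s$, the following hold for all $m$ simultaneously.
\begin{enumerate}
\item[(a)] The kernel of $\cG_s\to\pi_*(\cF_s/J^{m+c}\cF_s)$ lies in $J^m\cG_s$.
\item[(b)] The reduction modulo $J^m$ of a section of $\pi_*(\cF_s/J^{m+c}\cF_s)$ lifts locally to $(\pi_*\cF)_s$.
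\end{enumerate}
\end{lemma}

\begin{proof}
Work over $R$ with $W$ affine. The modules $\bigoplus_mR^i\pi_*(J^m\cF)$ are finite over $\bigoplus_mJ^m$ \cite[3.3.2]{EGA}. Put $Q_m=\ker(R^1\pi_*(J^m\cF)\to R^1\pi_*\cF)$. As in the proof of the theorem on formal functions \cite[4.1.7]{EGA}, there is $c$ such that, for all $m$,
\[
\cG\cap\pi_*(J^{m+c}\cF)\subset J^m\cG\qquad\text{and}\qquad Q_{m+c}\to Q_m\text{ is zero}.
\]
Apply generic flatness to $\bigoplus_mR^i\pi_*(J^m\cF)$, to $\cF$, and to the graded modules of the filtrations that the $J^m\cF$ induce on $\cF$, $R^i\pi_*\cF$, $\cG$ and $\pi_*\cF/\cG$. Locally these are finitely many finite modules over finitely generated $R$-algebras. After one localization of $R$, the sheaves $R^i\pi_*(J^m\cF)$, $Q_m$ and $\cG\cap\pi_*(J^m\cF)$ therefore commute with reduction for every $m$. The two displayed facts give (a) and (b).
\end{proof}

\begin{lemma}\label{ar}
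Let $W$ be a smooth $K$-variety, $J\subset\cO_W$ an ideal, $N$ a coherent sheaf, and $c,b$ positive integers. For $n_2\gg n_1\gg0$ and almost all $s$, the following holds. Let $\cK$ be any complex of $\cO_{W_s}$-modules in degrees $[0,b]$, whose terms are locally finite sums of copies of $N_s$, and whose cohomology is killed by $J^c$. Then:
\begin{enumerate}
\item[(a)] $\cK\to\cK/J^{n_1}\cK$ has a left inverse in $D(W_s)$;
\item[(b)] for every cohomological functor $\Phi$, the object $\Phi(\cK)$ maps isomorphically onto the image of $\Phi(\cK/J^{n_2}\cK)\to\Phi(\cK/J^{n_1}\cK)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider inverse systems $(A_n)$ depending on $s$ and $\cK$. Call such a system \emph{null} if for each $n$ there is $m$ such that $A_m\to A_n$ vanishes for almost all $s$ and all $\cK$. Null systems are stable under subquotients and extensions.

For a fixed coherent sheaf $G$ on $W$ and $i>0$, the system $\Tor_i(G,\cO/J^n)$ is pro-zero by the Artin--Rees lemma. Hence $\Tor_i(G_s,\cO/J^n)$ is null. It follows that $\Tor_i(\cO/J^c,J^n)$ is null for $i>0$, and this is obvious for $i=0$. By the change of rings spectral sequence for $\cO\to\cO/J^c$, the systems $\Tor_i(\cH^j\cK,J^n)$ are null. Thus $\cK\otimes^LJ^n$ has null cohomology.

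Taking $G=N$, we see that $\Tor_i(\cK^j,J^n)$ for $i>0$, and the kernel of $\cK^j\otimes J^n\to J^n\cK^j$, are null. Therefore $J^n\cK$ has null cohomology.

For complexes in degrees $[0,b]$, a composite of $b+1$ maps that vanish on cohomology sheaves is zero in the derived category. So we can choose $n_1$ and $n_2$ such that $J^{n_1}\cK\to\cK$ and $J^{n_2}\cK\to J^{n_1}\cK$ are zero in $D(W_s)$. Both assertions follow from the triangles $J^n\cK\to\cK\to\cK/J^n\cK$.
\end{proof}

\section{The inverse Cartier transform along a Legendrian}

\subsection{Germs of connections}

Let $(W,B)$ be a log pair over $K$, and let $Z\subsetneq W$ be closed, with radical ideal $J$. For $0<\epsilon<1$ put $n=\lfloor\epsilon p\rfloor$. Let $Z'_\epsilon\subset W'_s$ be defined by $J^n$, and put $Z_\epsilon=F^{-1}(Z'_\epsilon)$.

\begin{definition}
A \emph{germ} on $(W,B)$ along $Z$ is an invertible sheaf on $Z_\epsilon$, given for some $\epsilon$ and almost all $s$, together with an integrable logarithmic connection on it as an $\cO_{W_s}$-module. A morphism of germs is a horizontal map, defined for almost all $s$ after decreasing $\epsilon$. Two morphisms are identified if they agree for almost all $s$ after a further decrease.
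\end{definition}

If $J$ is locally generated by $r$ elements, the ideal of $Z_\epsilon$ lies between $J^{p(n+r)}$ and $J^{pn}$. So any construction which takes data modulo $J^m$ to data modulo $J^{\lfloor m/e\rfloor-c}$, with $c,e$ independent of $s$ and $m$, is a construction on germs. We use this without comment. Germs can be tensored, and pulled back along morphisms of log pairs that map one closed set into the other.

A form $\nu\in\Gamma(W,J\Omega^1_W(\log B))$ is a Higgs field of level $<p$ on $\cO_{Z'_\epsilon}$. Hence it defines a germ
\[
\cN(\nu)=\Cn(\cO_{Z'_\epsilon},\nu').
\]
This germ is additive in $\nu$ and compatible with pullback. Its $p$-curvature is $-\nu'$.

\begin{lemma}\label{descent}
Let $\pi:(P,B_P)\to(W,B)$ be a proper birational morphism of log pairs.
\begin{enumerate}
\item[(a)] The functor $\pi^*$ from germs along $Z$ to germs along $\pi^{-1}(Z)$ is fully faithful.
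\item[(b)] Suppose that $B$ and $B_P$ are empty, that $\pi$ is a composite of blow-ups in smooth centres lying over $Z$, and that $J\cO_P$ is invertible. Let $L$ be a germ whose underlying line bundle is trivial on $\pi^{-1}(Z)_{\mathrm{red}}$. Then $L$ descends to $W$. If its $p$-curvature is the pullback of a form on $W'_s$, that form is the $p$-curvature of the descended germ.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\pi_*\cO_P=\cO_W$. Trivialize the two line bundles locally on $W_s$. By Lemma \ref{ff}, a linear map between their pullbacks descends uniquely, and so the local descents glue. Horizontality descends by Lemma \ref{ff}(a), applied to $\Omega^1_W(\log B)\subset\pi_*\Omega^1_P(\log B_P)$.

(b) Choose an effective divisor $A$ with support $\pi^{-1}(Z)$, such that $-A$ is $\pi$-ample and $J^e\cO_P\subset\cO(-A)\subset J\cO_P$ for some $e$. There is $m_0\geq1$ such that $R^i\pi_*\cO(-jA)=0$ over $R$ for $i>0$ and $j\ge m_0$. Since these line bundles are $R$-flat, the same vanishing holds on $P_s$. Put $m=\lfloor pn/e\rfloor$, which is at least $m_0$ for almost all $s$, and restrict $L$ to $mA$.

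Let $\hat\cO$ be the completed local ring of $W_s$ at a closed point of $Z_s$, and put $\hat P=P_s\times_{W_s}\operatorname{Spec}\hat\cO$. For $j\ge m$, the obstruction to extending a line bundle from $jA$ to $(j+1)A$ on $\hat P$ lies in
\[
H^2\bigl(\hat P,\cO(-jA)/\cO(-(j+1)A)\bigr)=0.
\]
By Grothendieck's existence theorem, $L|_{mA}$ extends to a line bundle $\hat L$ on $\hat P$. It has degree zero on every curve in the closed fibre. Now $\hat P$ arises from $\operatorname{Spec}\hat\cO$ by blow-ups in regular centres. The formula for the Picard group of such a blow-up shows inductively that $\hat L$ comes from $\operatorname{Spec}\hat\cO$. Hence $\hat L$ is trivial.

By flat base change, $\pi_*(L|_{mA})$ is therefore invertible over $\pi_*\cO_{mA}=\cO_{W_s}/\pi_*\cO(-mA)$, and its pullback to $mA$ is $L|_{mA}$. Lemma \ref{ff}(a) gives $\pi_*\cO(-mA)\subset J^{m-c}$. So the line bundle descends.

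Choose local generators of the descended bundle. Since $\pi_*\Omega^1_P=\Omega^1_W$, Lemma \ref{ff} shows that the corresponding connection forms descend uniquely. Thus they define a connection. Its curvature and $p$-curvature are determined by their pullbacks, by Lemma \ref{ff}(a) for $\Omega^2_W$ and for the twist of $\Omega^1_W$.
\end{proof}

\subsection{The germ attached to a form}

Let $\mu$ be a regular $1$-form on $W$. We say that $\mu$ is \emph{null on $Z$} if its pullback along every morphism from a smooth variety into $Z$ is zero. We use three facts.

\begin{enumerate}
\item[(N1)] It suffices that $\mu$ restrict to zero on a dense smooth open subset of $Z$. Indeed, $\mu$ then pulls back to zero on a resolution of $Z$. Any smooth variety over $Z$ is dominated by one that maps to this resolution, and dominant maps in characteristic zero are injective on forms.
\item[(N2)] If $g^*\mu$ is null on $Z_1$, then $\mu$ is null on the closure of $g(Z_1)$. This follows from (N1) and the same injectivity.
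\item[(N3)] If $\mu$ lies in $J\Omega^1_W(\log B)$, then it is null on $Z$. Indeed, a smooth variety over $Z$ maps generically into one locally closed stratum of $(W,B)$. Along that stratum, the kernel of $\Omega^1_W\to\Omega^1_W(\log B)$ is its conormal bundle.
\end{enumerate}

\begin{proposition}\label{germ}
To each form $\mu$ that is null on $Z\subsetneq W$ one can attach a germ $\cL(\mu)$ on $(W,\emptyset)$ along $Z$, with $p$-curvature $-\mu'$. There are isomorphisms:
\begin{enumerate}
\item[(1)] $\cL(\mu_1+\mu_2)\cong\cL(\mu_1)\otimes\cL(\mu_2)$;
\item[(2)] $g^*\cL(\mu)\cong\cL(g^*\mu)$ along $Z_1$, if $g:W_1\to W$ and $Z_1\subset g^{-1}(Z)\ne W_1$;
\item[(3)] $\cL(\mu)\cong\cN(\mu)$ as germs on $(W,B)$, if $\mu$ lies in $J\Omega^1_W(\log B)$;
\item[(4)] $\cL(da)\cong(\cO,d-da)$, if $a$ is a nonconstant function vanishing on $Z$.
\end{enumerate}
The isomorphisms in (2) are transitive, and the others are compatible with them.
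\end{proposition}

\begin{proof}
Choose $\pi:P\to W$ as in Lemma \ref{descent}(b), such that $E=\pi^{-1}(Z)_{\mathrm{red}}$ is a simple normal crossing divisor. Locally write $E=\{x_1\cdots x_r=0\}$. The form $\pi^*\mu$ restricts to zero on each component of $E$. So its coefficient of $dx_j$ is divisible by every $x_i$ with $i\le r$ and $i\ne j$. This says that
\[
\pi^*\mu\in\Gamma\bigl(P,\Omega^1_P(\log E)(-E)\bigr).
\]
Hence the germ $\cN(\pi^*\mu)$ is defined on $(P,E)$ along $E$.

Its connection forms $\zeta_i(\pi^*\mu')$ lie in $\Omega^1_P(\log E)(-pE)\subset\Omega^1_P(-(p-1)E)$. Its transition functions are truncated exponentials of sections of $\cO(-pE)$. The same formulas therefore define a germ on $(P,\emptyset)$. This germ has $p$-curvature $-\pi^*\mu'$, and its line bundle is trivial on $E$. Define $\cL(\mu)$ to be its descent under Lemma \ref{descent}(b).

Property (1) follows from the additivity of $\cN$. For (2), note that $\pi$ is an isomorphism outside $Z$ and that $g^{-1}(Z)\neq W_1$. So there is a smooth proper birational model $P_1\to W_1$ mapping both to $P$ and to the resolution chosen for $Z_1$. We may equip it with a simple normal crossing divisor containing the inverse images of both boundary divisors. On this log pair, both sides of (2) pull back to $\cN$ of the pullback of $\mu$. Lemma \ref{descent}(a) descends this identification. The same argument proves (3), with $g=\mathrm{id}$ and a divisor that also contains the inverse image of $B$.

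Any two choices of $P_1$ are dominated by a third, and the pullback isomorphisms for $\cN$ are transitive. By faithfulness, our isomorphisms are independent of $P_1$ and have the stated compatibilities. In particular, $\cL(\mu)$ is canonically independent of $\pi$.

For (4), first take $W=\A^1$, $Z=\{0\}$ and $a=t$. The two germs have the same $p$-curvature. By Cartier descent \cite[Theorem 5.1]{K1}, they differ by the Frobenius pullback of a line bundle on the Artinian scheme $Z'_\epsilon$. So they are isomorphic. Fix an isomorphism once and for all, and pull it back along $a$ using (2).
\end{proof}

The last isomorphism can be given by the Artin--Hasse exponential, which plays the same role in \cite{OV,Z}.

\subsection{Construction of the transform}\label{construction}

Let $W\to Y$ be a vector bundle over a log pair $(Y,D)$, and give $W$ the inverse image of $D$. Let $L$ be a germ whose $p$-curvature is a section of the pullback of $\Omega^1_{Y'_s}(\log D'_s)$. The connection of $L$ relative to $Y_s$ then has zero $p$-curvature. By Cartier descent relative to $Y_s$, its horizontal sections form an invertible sheaf
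\[
L^\natural\quad\text{on}\quad Y_s\times_{Y'_s}Z'_\epsilon .
\]
By integrability, $L^\natural$ inherits a logarithmic connection along $Y_s$. This connection is $\cO_{W'_s}$-linear and has the same $p$-curvature as $L$.

The operation $\natural$ commutes with tensor products, and with pullback along any map of total spaces covering a morphism of the bases. Suppose that $\nu$ is a section of $J\cdot(\Omega^1_Y(\log D)\otimes\cO_W)$. Computing with Frobenius liftings on $W$ that cover liftings on $Y$, we find
\begin{equation}\label{natural}
\cN(\nu)^\natural\otimes_{\cO_{W'_s}}Q=\Cn(Q,\nu')
\end{equation}
for every quasi-coherent $\cO_{Z'_\epsilon}$-module $Q$. The right side is formed on $(Y_s,D_s)$.

\begin{definition}
Let $\Lambda\subset J^1X$ be a closed set on which $\alpha$ is null. The germ
\[
\cP_X=\cL(\alpha)\otimes(\cO,d-dt)
\]
along $\Lambda$ has $p$-curvature $-\lambda'$. Put $\cE_X=\cP_X^\natural$. For a coherent sheaf $N$ supported on $\Lambda$, define the $\cD_{X_s}$-module
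\[
C^{-1}(N)=\cE_X\otimes_{\cO_{J^1X'_s}}N'_s.
\]
\end{definition}

This makes sense because $N'_s$ is an $\cO_{\Lambda'_\epsilon}$-module for almost all $s$. It is independent of $\Lambda$ by Proposition \ref{germ}(2). It is exact in $N$, since $F_*\cE_X$ is locally free of rank $p^d$ on $\Lambda'_\epsilon$.

\begin{proof}[Proof of Theorem \ref{thmA}(1) and (2)]
Along the zero section of $J^1X$, Proposition \ref{germ} gives $\cP_X\cong\cN(\lambda)$. So \eqref{natural} recovers the nilpotent transform. The map $(\xi,t)\mapsto(\xi-df,t-f)$ preserves $\alpha$. It therefore pulls $\cP_X$ back to $\cP_X\otimes(\cO,d+df)$. This proves (1).

We claim that $\Lambda\to T^*X$ is finite. Consider a map from a punctured smooth curve to $\Lambda$ whose projection to $T^*X$ extends over the puncture. Then $dt=\lambda$ is regular at the puncture. In characteristic zero this forces $t$ to be regular. So $\Lambda\to T^*X$ is proper and affine, which proves the claim.

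A vector bundle of constant rank on a semilocal scheme is free. Hence $F_*\cE_X$ is free over the inverse image of a neighbourhood of any point of $T^*X'_s$. This gives (2), and also the coherence of $C^{-1}(N)$.
\end{proof}

\section{De Rham--Higgs comparison for direct images}

\subsection{Statement}

Let $(Y,D)$ be a log pair. Let $T$ be the product of its logarithmic cotangent bundle with $\A^1$, and let $\lambda_Y$ be the tautological logarithmic form. We consider a coherent sheaf $N$ on $T$, a closed set $\Lambda$ containing its support, and a germ $\cP$ along $\Lambda$, of one of two types.

\emph{Type I.} Here $D=\emptyset$, the form $\alpha_Y$ is null on $\Lambda$, and $\cP=\cP_Y$.

\emph{Type II.} Here $(E,\theta)$ is a nilpotent logarithmic Higgs bundle and $g\in\cO(Y)$. The sheaf $N$ is $E$, with Higgs field $\theta-dg$ and with $t$ acting by $-g$. The set $\Lambda$ is the section $(-dg,-g)$ of $T\to Y$, and $\cP=\cN(\lambda_Y+dg)\otimes(\cO,d+dg)$.

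In both cases put $C^{-1}(N)=\cP^\natural\otimes N'_s$. For Type II, \eqref{natural} shows that this is $\Cn(E'_s)\otimes(\cO,d+dg)$.

Let $f:Y\to X$ be a morphism to a smooth variety. Put $W=T\times_XT^*X$, a vector bundle over $Y$, with points $(y,\eta,t,\xi)$. Define
\[
r:W\to T,\quad r=(y,\eta,t),\qquad\qquad q:W\to J^1X,\quad q=(f(y),\xi,t).
\]
The form $\mu=r^*\lambda_Y-q^*\lambda_X=\eta-f^*\xi$ is a section of $\Omega^1_Y(\log D)\otimes\cO_W$. Let $Z$ be the intersection of $r^{-1}(\Lambda)$ with the zero locus of $\mu$, and let $J$ be its radical ideal. For $N$, and for a logarithmic connection $M$ on $Y$ or $Y_s$, define
\begin{align*}
f^i_\sharp N&=\omega_X^{-1}\otimes R^{i+\dim Y}q_*\bigl(r^*N\otimes\Omega^\bullet_Y(\log D),\ \mu\wedge\bigr),\\
f^i_+M&=R^{i+\dim Y}f_*\,\Omega^*(M\otimes f^*\cD_X)\otimes\omega_X^{-1}.
\end{align*}
In the second line, $\omega_X^{-1}$ turns a right $\cD$-module into a left one. For $D=\emptyset$ this is the usual direct image.

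\begin{theorem}\label{direct}
Let $N$ be of Type I or II. For almost all $s$, the following hold.
\begin{enumerate}
\item[(a)] $F_*\Omega^*(C^{-1}N)\cong\Omega^*(N'_s)$ in $D(Y'_s)$.
\item[(b)] If $q|_Z$ is proper, then $f^i_\sharp N$ is a Legendrian Higgs sheaf, and
\[
f^i_+C^{-1}(N)\cong C^{-1}(f^i_\sharp N).
\]
This isomorphism is natural in $N$ for fixed $\Lambda$ and $\cP$. It is equivariant for any finite group acting on the data over $X$.
\end{enumerate}
\end{theorem}

The zero locus of $\mu$ is isomorphic to $Y\times_XJ^1X$. So $q|_Z$ is proper if $f$ is proper, and Theorem \ref{thmA}(3) and (4) are special cases. For Type II, it suffices that $(f,g):Y\to X\times\A^1$ be proper.

\subsection{Proof of Theorem \ref{direct}}

We make no properness assumption until the last step. Let $\Lambda_X$ be the closure of $q(Z)$.

\emph{Step 1: comparison of germs.} We show that $\alpha_X$ is null on $\Lambda_X$, and that along $Z$
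\begin{equation}\label{key}
r^*\cP\otimes q^*\cP_X^{-1}\cong\cN(\mu).
\end{equation}
The forms $q^*\alpha_X$ and, for Type I, $r^*\alpha_Y$ are nonzero because they contain $dt$. So neither $q$ nor $r$ maps all of $W$ into a set on which the contact form is null. Hence Proposition \ref{germ}(2) will apply to these maps.

For Type I we have $q^*\alpha_X=r^*\alpha_Y-\mu$, and both terms on the right are null on $Z$. By (N2), $\alpha_X$ is null on $\Lambda_X$. The factors $(\cO,d-dt)$ cancel in \eqref{key}. By Proposition \ref{germ}, what remains is $\cL(\mu)\cong\cN(\mu)$.

For Type II put $a=t+g$ and $\nu=q^*\lambda_X+dg$. The function $a$ vanishes on $Z$. The form $\nu$ is regular. It equals $(r^*\lambda_Y+dg)-\mu$, so as a logarithmic form it has coefficients in $J$. By (N3), $q^*\alpha_X=\nu-da$ is null on $Z$, and (N2) applies again. Proposition \ref{germ} gives
\[
q^*\cP_X\cong\cN(\nu)\otimes(\cO,d+da-dt)=\cN(\nu)\otimes(\cO,d+dg).
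\]
Since $r^*\cP=\cN(r^*\lambda_Y+dg)\otimes(\cO,d+dg)$, we obtain \eqref{key}.

\emph{Step 2: two complexes supported on $Z$.} Consider the complexes of $\cO_{W'_s}$-modules
\[
\cK_\dR=F_*\Omega^*\bigl(C^{-1}(N)\otimes f^*\cD_{X_s}\bigr),\qquad
\cK_\Hig=\bigl(r^*N\otimes\Omega^\bullet_Y(\log D),\ \mu\wedge\bigr)'_s.
\]
On the first, $\cO_{T'_s}$ acts through $N'_s$ and $\cO_{T^*X'_s}$ acts through the centre of $\cD_{X_s}$. It also has a compatible right $\cD_{X_s}$-action.

The sheaf $\cP^\natural$ is invertible, $\cD_{X_s}$ is a vector bundle on $X_s\times_{X'_s}T^*X'_s$, and $F$ is finite flat. Hence the terms of both complexes are locally finite sums of copies of $r^*N'_s$.

The components of $\mu'$ kill the cohomology of the Koszul complex $\cK_\Hig$. They also kill that of $\cK_\dR$. Indeed, for a logarithmic coordinate vector field $\delta$, the operator $\nabla_\delta$ is null-homotopic by Cartan's formula. Moreover $\delta^p$ is $0$ or $\delta$, and $\nabla_\delta^p-\nabla_{\delta^p}=-\mu'(\delta')$.

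A fixed power of $J$ lies in the ideal generated by $\operatorname{Ann}(r^*N)$ and the components of $\mu$. So Lemma \ref{ar} applies to both complexes, with the same integers $n_1\le n_2$.

\emph{Step 3: comparison modulo $J^n$.} The dual connection $\cE_X^{-1}$ has $p$-curvature $\lambda'_X$. Thus $F_*\cE_X^{-1}$ is a module of rank $p^d$ over the pullback of $F_*\cD_{X_s}$ to $(\Lambda_X)'_\epsilon$. By the Azumaya property, this pullback is the bimodule
\[
\mathcal End(F_*\cE_X^{-1})=F_*\cE_X^{-1}\otimes\cR,\qquad\cR=(F_*\cE_X^{-1})^\vee .
\]
The Cartier operator on top forms is the trace for Frobenius duality. It gives an isomorphism
\begin{equation}\label{dual}
\cR\cong F_*(\omega_{X_s}\otimes\cE_X)\otimes\omega_{X'_s}^{-1}.
\end{equation}
This is an isomorphism of right $\cD$-modules, because the Cartier operator kills Lie derivatives of top forms.

Let $n\le n_2$. For almost all $s$, all our germs are defined modulo $J^n$, and $n+\dim Y<p$. We obtain
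\begin{align}
\cK_\dR/J^n\cK_\dR
&\cong F_*\Omega^*\bigl((r^*\cP\otimes q^*\cP_X^{-1})^\natural\otimes(r^*N'_s/J^n)\bigr)\otimes q^*\cR\notag\\
&\cong F_*\Omega^*\bigl(\Cn(r^*N'_s/J^n,\mu')\bigr)\otimes q^*\cR\notag\\
&\simeq(\cK_\Hig/J^n\cK_\Hig)\otimes q^*\cR.\label{modn}
\end{align}
The second line uses \eqref{key} and \eqref{natural}. The third is Lemma \ref{nil}, which applies because $\mu'$ has level $<n$ modulo $J^n$. By the naturality in that lemma, its quasi-isomorphisms are $\cO_{W'_s}/J^n$-linear. So they can be tensored with the locally free sheaf $q^*\cR$. The resulting comparison is right $\cD_{X_s}$-linear and compatible with decreasing $n$.

\emph{Step 4: removal of $J^n$.} For (b), apply Lemma \ref{ar}(b) to both complexes with $\Phi=R^jq_*$. By \eqref{modn} for $n_1$ and $n_2$, and the projection formula, we get an isomorphism of right $\cD_{X_s}$-modules
\[
R^jq_*\cK_\dR\cong R^jq_*\cK_\Hig\otimes\cR .
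\]
Since $q|_Z$ is proper, the Higgs direct images are coherent and supported on $\Lambda_X$. In particular they commute with reduction. Substituting \eqref{dual} and passing to left modules proves the isomorphism in (b). Each step is natural in $N$. Each is also compatible with automorphisms over $X$, by the compatibilities in Proposition \ref{germ} and Lemma \ref{nil}.

For (a), take $X$ to be a point. Then $dt$ is null on $\Lambda_X\subset\A^1$, so $\Lambda_X$ is finite and the line bundle $\cR$ is trivial. Consider
\[
\cK_\dR\longrightarrow\cK_\dR/J^{n_1}\cK_\dR\simeq\cK_\Hig/J^{n_1}\cK_\Hig\longrightarrow\cK_\Hig,
\]
where the last arrow is the left inverse from Lemma \ref{ar}(a). By Lemma \ref{ar}(b) and \eqref{modn} for $n_2$, the middle isomorphism identifies the embedded copies of $\cH^j\cK_\dR$ and $\cH^j\cK_\Hig$. Hence the composite is an isomorphism in $D(W'_s)$. Pushing it forward along the affine map $W'_s\to Y'_s$ proves (a).\qed

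\section{Mixed Hodge modules}

\subsection{Results from Hodge theory}

We use the following results of Saito \cite[2.14, 3.11, 3.27]{Sa}.

\begin{enumerate}
\item[(H1)] Morphisms of mixed Hodge modules are strict. For projective $f$, the filtered complex $f_+M$ is strict, and its cohomology modules underlie the direct image Hodge modules. Their weight filtrations are given, up to shift, by the images of the $f^i_+W_aM$.
\item[(H2)] Let $(Y,D)$ be a log pair, $j:U=Y\setminus D\to Y$ the inclusion, and $V$ a polarizable variation of Hodge structure on $U$ with unipotent local monodromy. Let $H$ be its filtered canonical extension. Then $\Omega^*(H\otimes\cD_Y)$ and $\Omega^*(H(-D)\otimes\cD_Y)$, shifted by $\dim Y$, are filtered resolutions of the right $\cD$-modules underlying $j_*V$ and $j_!V$.
\end{enumerate}

Here a variation is regarded as a Hodge module. The inclusion $H(-D)\subset H$ induces the natural map $j_!V\to j_*V$.

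Let $f:Y\to X$ be projective. The graded complex of $\Omega^*(M\otimes f^*\cD_X)$ has differential $\theta+f^*\xi$. Passing from right to left modules changes the sign of $\xi$. Therefore (H1) and (H2) give
\begin{equation}\label{strict}
\Gr f^i_+M=f^i_\sharp\Gr M
\end{equation}
when $M$ is a mixed Hodge module on $Y$, and also when $M$ is $H$ or $H(-D)$. In the latter cases $\Gr M$ is of Type II with $g=0$. Over $R$, the graded complex has coherent direct images. Hence the $f^i_+M$ are coherent $\cD$-modules over $R$, and they commute with reduction for almost all $s$.

\begin{lemma}\label{shriek}
Let $H$ be a logarithmic connection on a vector bundle over $(Y_s,D_s)$, with nilpotent residues. Then $f^i_+H(-pD)\to f^i_+H(-D)$ is an isomorphism.
\end{lemma}

\begin{proof}
Pass from $D$ to $pD$ by adding one component at a time. Each successive quotient is $H(-B)|_{D_l}$, where the component $D_l=\{x=0\}$ has multiplicity $b\in[1,p-1]$ in $B$. On the complex $\Omega^*(H(-B)|_{D_l}\otimes f^*\cD_{X_s})$, the operator $\nabla_{x\partial_x}$ is $b$ plus a nilpotent operator. It is both invertible and null-homotopic, so this complex is acyclic.
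\end{proof}

\subsection{Proof of Theorem \ref{thmB}}

Call a choice of isomorphisms \eqref{main} a \emph{Cartier structure} on $M$. The functors $\Gr$ and $C^{-1}$ are exact. So kernels, images and cokernels of morphisms that respect Cartier structures inherit such structures. By \eqref{strict} and Theorem \ref{direct}(b) for Type I, so do projective higher direct images, functorially. This proves the last assertion of the theorem.

Let $U$ be smooth. Choose a log pair $(Y,D)$ with $U=Y\setminus D$, such that $f$ extends to a projective morphism on $Y$. We have $\Cn(\cO)=\cO$ and $\Cn(\cO(-D'))=\cO(-pD)$. Apply Theorem \ref{direct}(b) for Type II to the identity of $Y$. Together with (H2), \eqref{strict} and Lemma \ref{shriek}, it gives Cartier structures on $j_*\Q^H_U[\dim U]$ and $j_!\Q^H_U[\dim U]$.

These structures respect the weight filtrations. To see this, let $M$ be either module. Each $\Gr^W_aM$ is the sum, up to Tate twist, of the constant Hodge modules on the closed strata of $(Y,D)$ of one fixed codimension. For such a constant module, both the Hodge graded sheaf and the $p$-curvature sheaf are vector bundles on the conormal bundle of the stratum. No one of these conormal bundles contains another. Consequently $(W_aM)_s\subset M_s$ and $C^{-1}(\Gr W_aM)\subset C^{-1}(\Gr M)$ have the same description: each is the largest submodule supported on the Frobenius twist of the characteristic variety of $W_aM$. So the Cartier structure identifies them.

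Pushing forward to $X$ and using (H1) proves (1), (2) and (3) for smooth $U$.

Now let $U$ be singular. By Jouanolou's device there is an affine space bundle over $U$ with affine total space. Replacing $U$ by it changes $f_!\Q^H_U$ only by a shift and a twist. We may then embed $U$ as a closed subvariety of $X\times\A^m$ over $X$, with $m$ as large as we like. The complement $U_1$ is smooth, and there is a triangle
\[
f_!\Q^H_{U_1}\to\Q^H_X(-m)[-2m]\to f_!\Q^H_U .
\]
For large $m$, it identifies every nonzero $\cH^if_!\Q^H_U$ with $\cH^{i+1}f_!\Q^H_{U_1}$. This completes (2) and (3).

The intersection complex of $Z$ is the lowest weight part of $\cH^{\dim Z}$ of the direct image from its smooth locus. For $j:X\setminus Z\to X$, we have $\cH^i_Z(\cO_X)=\cH^{i-1}j_+\cO$ when $i\ge2$, and $\cH^1_Z(\cO_X)=\cH^0j_+\cO/W_d$. So these modules are included.\qed

\subsection{Proof of Theorem \ref{thmC}}

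We use the following form of Faltings' theorem \cite[Theorem 6.2]{Fa}; see \cite{LSZ,LSYZ,SZ} for its translation into the inverse Cartier transform.

\begin{enumerate}
\item[(H3)] Let $V$ be a Gauss--Manin connection of a smooth projective family over a smooth base. For almost all $s$, the divided Frobenius is an isomorphism $\varphi:\Cn((\Gr V)'_s)\to V_s$, compatible with base change. If the family has a projective semistable model over a log pair, then $\varphi$ extends to an isomorphism for the canonical extension of $V$.
\end{enumerate}

The transform $C^{-1}$ commutes with restriction to open sets. So we may assume that $X$ is projective. We may also shrink the base $U_0$ of the family so that it is affine. Let $V=\bigoplus V_j$ be the corresponding decomposition of the Gauss--Manin connection on $U_0$.

Choose a finite \'etale Galois cover $U\to U_0$, with group $G$, on which the integral monodromy is trivial modulo $3$. Choose a $G$-equivariant projective log pair $(Y,D)$ compactifying $U$, with a $G$-invariant map $f:Y\to X$ extending $U\to X$. The local monodromies along $D$ are quasi-unipotent and trivial modulo $3$, hence unipotent. Let $H=\bigoplus H_j$ be the canonical extension of $V|_U$, and put $E_j=\Gr H_j$ and $E=\bigoplus E_j$.

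By (H3), there is a $G$-equivariant isomorphism $\varphi:\Cn(E'_s)\to H_s$ over $U_s$. We claim that it extends to $Y_s$. Apply semistable reduction \cite{KKMS} at the generic point of a component of $D$. It gives a quasi-finite flat morphism of log pairs $(Y_1,D_1)\to(Y,D)$, whose image contains that point, and over which the family has a semistable model. Filtered canonical extensions with unipotent monodromy commute with this pullback. By (H3), $\varphi$ and $\varphi^{-1}$ have no poles on $(Y_1)_s$. By faithful flatness, they have no pole along the chosen component. This proves the claim, and gives
\[
\bigoplus_{j=1}^m\Cn((E_j)'_s)\cong\bigoplus_{j=1}^m(H_j)_s .
\]

Since $V_j$ is irreducible, the equivariant horizontal endomorphisms of $H_j$ are scalars. As $Y$ is projective, this remains true for $(H_j)_s$ for almost all $s$. Thus the right side has exactly $m$ indecomposable summands, while the left side has $m$ nonzero summands. The Krull--Schmidt theorem holds for equivariant logarithmic connections on $Y_s$. It gives a permutation $\tau$ with
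\begin{equation}\label{perm}
\Cn((E_j)'_s)\cong(H_{\tau(j)})_s .
\end{equation}

The map $U\to X$ is affine and quasi-finite. By (H2), $S_j$ is therefore the $G$-invariant part of the image of $f^0_+H_j(-D)\to f^0_+H_j$. For an equivariant logarithmic connection $L$ on $Y_s$, put
\[
\Psi(L)=\operatorname{im}\bigl(f^0_+L(-pD)\to f^0_+L\bigr)^G .
\]
Lemma \ref{shriek} gives $\Psi((H_j)_s)=(S_j)_s$. The naturality and equivariance in Theorem \ref{direct}(b) give
\[
\Psi\bigl(\Cn((E_j)'_s)\bigr)\cong C^{-1}\Bigl(\operatorname{im}\bigl(f^0_\sharp E_j(-D)\to f^0_\sharp E_j\bigr)^G\Bigr)=C^{-1}(\Gr S_j).
\]
The last equality holds because (H1) and \eqref{strict} pass to filtered direct summands. Applying $\Psi$ to \eqref{perm} finishes the proof.\qed

\section{Further consequences}

\subsection{The $p$-curvature of a Hodge module}

\begin{proof}[Proof of Corollary \ref{corE}]
The sheaf $\Gr M$ is graded, so it is invariant under $\xi\mapsto-\xi$. The first assertion is thus Theorem \ref{thmA}(2).

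Let $M_1$ and $M_2$ satisfy \eqref{main} and have isomorphic $\cD$-modules. Fix a complex point of $T^*X$, with ideal $\mathfrak m$, and enlarge $K$ so that it is rational. For a fixed $n$ put $A_l=\Gr M_l/\mathfrak m^n\Gr M_l$. By the first assertion and the Krull--Schmidt theorem, $(A_1)'_s\cong(A_2)'_s$ for almost all $s$.

The space $\operatorname{Hom}(A_1,A_2)$ commutes with reduction. So the determinant is a nonzero polynomial function on it, and $A_1\cong A_2$. Finite modules over a Noetherian local ring that are isomorphic modulo every power of the maximal ideal are isomorphic \cite{Gu}. This proves the second assertion.
\end{proof}

\subsection{Exponential Gauss--Manin systems}

\begin{proof}[Proof of Theorem \ref{thmF}]
Let $M=(\cO_Y,d+dg)$, regarded as a logarithmic connection on $(Y,D)$. The function $g$ is regular on $Y$. So, over $K$, the resolution in (H2) for the constant variation, twisted by $dg$, gives $f^i_+M=\cH^if_+(\cO_U,d+dg)$.

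Let $N$ be the sheaf of Type II attached to $(E,\theta)=(\cO_Y,0)$ and $g$. Then $C^{-1}(N)=M_s$. Since $(f,g)$ is proper, Theorem \ref{direct}(b) gives
\[
f^i_+(M_s)\cong C^{-1}(f^i_\sharp N).
\]
The complex defining $f^i_\sharp N$ has differential $-(dg+f^*\xi)\wedge$. So the direct image of $f^i_\sharp N$ under $(\xi,t)\mapsto-\xi$ is $\omega_X^{-1}\otimes\mathcal J^i$. By Theorem \ref{thmA}(2), it remains to show that $f^i_+M$ commutes with reduction. It suffices to prove that it is a coherent $\cD$-module over $R$. We use the pole order complexes familiar from \cite{ESY}.

Extend $(Y,D)$ to a log pair $(\bar Y,\bar D)$, projective over $X\times\mathbb P^1$, such that $\bar Y\setminus\bar D=U$ and $\bar Y\setminus Y$ is the support of the pole divisor $P$ of $g$. Invert the multiplicities of $P$ in $R$. Then $dg$ is a section of $\Omega^1_{\bar Y}(\log\bar D)(P)$ that vanishes nowhere on $P$. The direct image of $\Omega^*(M\otimes f^*\cD_X)$ under the affine map $Y\to\bar Y$ is the union of the subcomplexes
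\[
\cK(j)^a=\Omega^a_{\bar Y}(\log\bar D)((a+j)P)\otimes f^*\cD_X,\qquad j\ge0.
\]
On $\cK(j+1)/\cK(j)$ the differential is $dg\wedge$, so this quotient is acyclic. Hence $\cK(0)$ computes the direct image over $R$. Each term of $\cK(0)$ is a coherent sheaf tensored with $f^*\cD_X$, and $\bar Y\to X$ is projective. So its higher direct images are coherent $\cD$-modules, as required.
\end{proof}

\end{document}
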